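\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\Mod{\operatorname{Mod}}

\title{Plats and Heegaard splittings without stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any two bridge surfaces for a link in a closed oriented 3--manifold become isotopic once their genus and number of bridges have been raised far enough. We show that nothing needs to be raised. For all $g$ and $n$ there is a finite set of templates, independent of the manifold and the link, such that any two bridge surfaces of genus at most $g$ with at most $n$ bridges are, up to diffeomorphism, the two sides of one template. No hypothesis is placed on the manifold, the link or the surfaces. For links in $S^3$ it follows that finitely many rules, each of which rearranges the blocks of a braid word, account for all coincidences between $2n$--plats modulo Hilden's subgroup. For the empty link we obtain a Reidemeister--Singer theorem without stabilization, which Birman and Menasco asked for.
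\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}

Let $M$ be a closed connected oriented 3--manifold and let $L\subset M$ be an unoriented link, possibly empty. A $(g,n)$ \emph{bridge surface} for $(M,L)$ is a Heegaard surface $\Sigma$ of genus $g$, with its two handlebodies ordered, such that $L$ meets each handlebody in a family of $n$ trivial arcs. When $L$ is empty this is a Heegaard splitting. When $g=0$ it presents a link in $S^3$ as a $2n$--plat. \emph{Stabilization} adds a trivial handle to $\Sigma$, and \emph{perturbation} adds a trivial bridge.

\begin{theorem}[Reidemeister \cite{Re}, Singer \cite{Si}, Birman \cite{Bi}, Hayashi \cite{Ha}]\label{thm:classical}
Any two bridge surfaces for $(M,L)$ become isotopic after some stabilizations and perturbations.
\end{theorem}

Let $\Mod_{g,n}$ be the mapping class group of a surface of genus $g$ with $2n$ marked points. Let $\cH_{g,n}$ be the subgroup of classes which extend over a fixed handlebody with $n$ trivial arcs. Gluing two copies of this handlebody by $x\in\Mod_{g,n}$ gives a pair $(M_x,L_x)$ with a bridge surface, and the double coset $\cH_{g,n}\,x\,\cH_{g,n}$ classifies the triple. For $g=0$, $L_x$ is the plat closure of a braid and $\cH_{0,n}$ comes from Hilden's subgroup of the braid group. One would like to know which double cosets give the same manifold or link. Theorem~\ref{thm:classical} answers this only by passing to larger groups, where the moves are hard to follow.

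Direct answers are known in special cases.
\begin{enumerate}
\item Schubert \cite{Sch} classified 2--bridge links. The only coincidence is that a 4--plat can be turned upside down. Otal \cite{Ot} showed that all plats of the unknot are standard, and Jang \cite{Ja2} treated 3--bridge spheres of arborescent links.
\item Waldhausen \cite{W1} showed that $S^3$ and $S^2\times S^1$ have one Heegaard splitting in each genus. Bonahon and Otal \cite{BO} treated lens spaces.
\item Rubinstein and Scharlemann \cite{RS2}, with a correction by Berge and Scharlemann \cite{BS}, listed the ways in which a manifold can have two splittings of genus two.
\item A bridge surface of large distance has no competitors of small complexity other than the obvious ones \cite{ST,To}.
\end{enumerate}
There are also finiteness and classification theorems for the splittings of one manifold at a time \cite{Joh,Li,CGK}. On the other hand, no fixed number of stabilizations is enough in Theorem~\ref{thm:classical} \cite{HTT,Jo}.

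Birman and Menasco \cite{BM} dealt with the corresponding difficulty in Markov's theorem. They replaced stabilization by a set of templates which is finite for each braid index. In \cite[Section 7, Problem (2)]{BM} they asked for moves of this kind for Heegaard splittings, and for a tool to take the place of their braid foliations. We solve this problem for all bridge surfaces. In particular we obtain a theorem for links of bounded bridge number, a much larger class than links of bounded braid index.

\subsection{Blocks and templates}\label{ss:templates}

Fix a tubular neighborhood $L\times D^2$. A \emph{height function} is a Morse function $f\colon M\to\R$ which is invariant near $L$ under rotation of $D^2$, and which has a local minimum or maximum at each critical point of $f|L$. Choose a generic gradient-like vector field tangent to $L$. The minima and the descending arcs of the index one points form a graph $\Gamma(f)$. The boundary of a regular neighborhood of $\Gamma(f)$ is a bridge surface $\Sigma(f)$, whose genus we call $g(f)$. It is well defined up to isotopy, and every bridge surface arises in this way.

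Let $f,f'$ be height functions. A \emph{block} is a compact connected surface $W\subset M-L$ with a collar $W\times[-1,1]$ in which the surfaces $W\times\{t\}$ are regular levels of both $f$ and $f'$. The two functions may cross $W$ in opposite directions. A \emph{template} is a tuple
\[ T=(M,L;\,f,f';\,W_1,\dots,W_k) \]
in which the $W_j$ are disjoint blocks.

Let $\varphi=(\varphi_1,\dots,\varphi_k)$, where $\varphi_j$ lies in the mapping class group $\Mod(W_j)$, taken relative to the boundary. Cut $M$ along each $W_j$ and reglue by $\varphi_j$. Both functions survive, with the same critical points. So we obtain a new pair $(M_\varphi,L_\varphi)$ with two bridge surfaces $\Sigma(f)$ and $\Sigma(f')$. We say that $T$ \emph{carries} $(M^*,L^*,\Sigma,\Sigma')$ if, for some $\varphi$, a diffeomorphism $(M^*,L^*)\to(M_\varphi,L_\varphi)$ takes the isotopy classes of $\Sigma$ and $\Sigma'$ to those of $\Sigma(f)$ and $\Sigma(f')$.

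Here are three examples.
\begin{enumerate}
\item Take $f'=-f$, with one block which fills a bridge surface apart from small discs around $L$. This template turns a plat upside down.
\item Take a connected sum, with a block in each summand, and turn only one summand upside down.
\item Take two disjoint curves on a Heegaard surface, each primitive in both handlebodies. For $f$, push the first curve down and the second up. For $f'$, do the opposite. Tori around the two curves are blocks, and regluing performs arbitrary Dehn surgeries. This gives the Dehn-derived pairs of \cite{BS}.
\end{enumerate}

\subsection{Statement of results}

A \emph{twist along a torus} is a diffeomorphism supported in a collar $T^2\times[0,1]$, where it has the form $(x,t)\mapsto(x+tv,t)$ with $v\in\mathbb{Z}^2$.

\begin{theorem}[Bridge surfaces without stabilization]\label{thm:main}
For all $g$ and $n$ there is a finite set $\cT(g,n)$ of templates with the following property. Let $L$ be any link in any closed connected oriented 3--manifold $M$. Let $\Sigma$ and $\Sigma'$ be bridge surfaces for $(M,L)$, each of genus at most $g$ and with at most $n$ bridges. Then there is a diffeomorphism $\theta$ of $(M,L)$ such that a template in $\cT(g,n)$ carries $(M,L,\Sigma,\theta\Sigma')$.

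If $M-L$ is irreducible, then $\theta$ may be taken to be a product of twists along essential tori in $M-L$. In particular, $\theta$ is not needed if $M-L$ is also atoroidal.
\end{theorem}

\begin{remark}
Any single pair of bridge surfaces is carried by a template without blocks, so the content of the theorem is that $\cT(g,n)$ is finite. Taking $\Sigma'$ to be minimal, we see that one template move takes any Heegaard splitting to one of least genus, and any plat to one with fewest bridges. Twists along tori play the part of the exchange moves in \cite{BM}: they can produce infinitely many isotopy classes \cite{Ja1}. They do not change the double coset.\hfill$\diamondsuit$
\end{remark}

A \emph{block word} in $\Mod_{g,n}$, with variables $\varphi_j\in\Mod(W_j)$, is an expression
\[ w(\varphi)=c\;\iota_1(\varphi_{j_1}^{\pm1})\cdots\iota_k(\varphi_{j_k}^{\pm1}) \]
in which every variable occurs exactly once. Here $c$ is a constant, and each $\iota_i$ is induced by an embedding of $W_{j_i}$ in the complement of the marked points.

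\begin{theorem}[The double coset form]\label{thm:words}
Given $(g,n)$ and $(g',n')$, there is a finite list of pairs $(w,w')$ of block words in $\Mod_{g,n}$ and $\Mod_{g',n'}$, the two words of a pair having the same variables, with the following property. The pairs $(M_x,L_x)$ and $(M_y,L_y)$ are diffeomorphic if and only if
\[ x\in\cH_{g,n}\,w(\varphi)\,\cH_{g,n}\qquad\text{and}\qquad y\in\cH_{g',n'}\,w'(\varphi)\,\cH_{g',n'} \]
for some $(w,w')$ in the list and some $\varphi$.
\end{theorem}

Thus two plats of the same link always differ in the way that Schubert's do. One cuts a braid into boundedly many blocks, permutes them, turns some of them over and changes a constant. The next corollary extends the theorems of Waldhausen and Otal.

\begin{corollary}\label{cor:rational}
For all $g$ and $h$, the set of $x\in\Mod_{g,0}$ such that $M_x$ has Heegaard genus at most $h$ is a finite union of sets $\cH\,c\,G_1\cdots G_k\,\cH$, where $\cH=\cH_{g,0}$ and each $G_j$ is the image of the mapping class group of a subsurface. The same holds, with $\cH=\cH_{0,n}$, for the set of $x\in\Mod_{0,n}$ such that $L_x$ has bridge number at most $m$. In particular, each of these sets is the image of a regular language.
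\end{corollary}

\begin{remark}
As in \cite{BM}, we prove that the list of templates is finite but do not write it down. The bounds in the proof grow quickly with $g$ and $n$.\hfill$\diamondsuit$
\end{remark}

\subsection{Plan of the paper}

In Section~\ref{s:start} we show how to surger the levels of a height function without changing its bridge surface. In Section~\ref{s:scaffolds} we introduce \emph{scaffolds}. A scaffold is a 2--complex near which both functions are under control, and it cuts the levels of $f$ into simpler surfaces.

In Section~\ref{s:rooms} we enlarge a scaffold, in boundedly many steps, until these surfaces are no more complicated than a pair of pants. Each step uses the comparison of two sweep-outs due to Rubinstein and Scharlemann \cite{RS1}, in Johnson's form \cite{Jo}. Spanning produces a block. Splitting produces a short path of curves, as in \cite{BaS,ST,Jo}. In those papers the path is used to bound a distance. Here we build it into the scaffold and repeat the comparison in what is left.

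In Section~\ref{s:finite} we show that the result has only finitely many forms. This is where the tori appear. The theorems are proved in Section~\ref{s:proof}, and Section~\ref{s:open} lists some problems.

\subsubsection*{Conventions}
Diffeomorphisms of 3--manifolds preserve orientation. A quantity is \emph{bounded} if it is at most a function of $g$, $n$ and quantities already known to be bounded. A simple closed curve in a surface is \emph{trivial} if it bounds a disc, \emph{peripheral} if it is parallel to a boundary circle or an end, and \emph{essential} if it is neither. Unless we say otherwise, `height' refers to $f$.

\section{Getting started}\label{s:start}

\subsection{Height functions}

We use the following standard facts; see \cite{Ce,La} and \cite[Section 4]{Jo}.

\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item[(a)] The isotopy class of $\Sigma(f)$ is constant along a generic path of height functions whose births and deaths have indices $(0,1)$ or $(2,3)$. A birth with indices $(1,2)$ stabilizes it.
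\item[(b)] Let a separating sphere in $M-L$ be a component of a regular level. Cut along it and cap each side by a ball with one critical point. Then $\Sigma(f)$ is the connected sum of the two resulting bridge surfaces.
\item[(c)] The genera of the components of a regular level add up to at most $g(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a generic path the graphs $\Gamma(\pm f)$ change by isotopies and edge slides. A $(2,3)$ birth does not affect $\Gamma(f)$, a $(0,1)$ birth does not affect $\Gamma(-f)$, and a $(1,2)$ birth adds a trivial loop. This gives (a). Statement (b) says that amalgamation along a sphere is connected sum. For (c), the first homology of a sublevel set is carried by a subgraph of $\Gamma(f)$, and its rank is at least the total genus of the boundary.
\end{proof}

Suppose that the sphere in (b) bounds a ball in $M-L$, and replace $f$ on that ball by a function with one critical point. By Waldhausen's theorem \cite{W1}, the old bridge surface is a stabilization of the new one. Here and below `a stabilization' means the result of zero or more stabilizations. It is determined up to isotopy by its genus.

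\subsection{Surgering the levels}

Let $Z\subset M-L$ be an orientable surface in general position with respect to $f$. The critical points of $f|Z$ are its \emph{tangencies}, and they are centers or saddles. A \emph{cap} is an open disc in $Z$, made of a center and the concentric level circles around it, whose frontier passes through a saddle. The cap is \emph{simple} if its frontier is one loop, and \emph{double} if it is a figure eight. If a loop in the level curve of a saddle bounds a disc in $Z$, then an innermost such loop in that disc bounds a simple cap.

A \emph{fold} is a circle of nondegenerate maxima or minima of $f|Z$, with a neighborhood $D^2\times S^1$ in which $f$ and $Z$ are invariant under rotation of $S^1$.

\begin{lemma}\label{lem:cap}
Let $\Delta$ be a cap. We can change $f$ near the closure of $\Delta$, without changing $\Sigma(f)$, so that the center and saddle disappear if $\Delta$ is simple, and are replaced by a fold if $\Delta$ is double. Up to isotopy, each level which crosses $\Delta$ is surgered along the subdisc of $\Delta$ that it cuts off. There are two new critical points. One is an extremum, and the other has index one or two and height as close as we like to that of the saddle.
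\end{lemma}

\begin{proof}
Assume that the center is a maximum. Let $q$ be the saddle and put $v=f(q)$. Let $Z^-$ be a nearby parallel copy of $Z$, on the side toward which $f$ decreases at $q$. The corresponding cap of $Z^-$ reaches below $v$. So it contains a disc $C$, with one tangency, whose boundary is a level circle of height $w<v$.

Near the top of $C$ choose coordinates in which $C=\{z=0\}$ and $f=\text{const}-x^2-y^2+z$. Put a wiggle in the last term, with its local minimum at $z=0$. This is a birth of an index two point $p\in C$ and an index three point. Now $C$ is a descending disc for $p$. Hence a deformation through Morse functions, supported near $C$, lowers $f(p)$ to a value between $w$ and $v$ \cite[Lemma 2.1]{La}. Every level that $p$ passes is surgered along a subdisc of $C$. By Lemma~\ref{lem:standard}(a), $\Sigma(f)$ is unchanged.

The level $v$ now contains an open disc $E$, lying between $Z$ and $Z^-$, with the same frontier as $\Delta$. Push $\Delta$ onto $E$ across the ball between them. If $\Delta$ is simple, tilt $E$ so that it rises toward $q$. This leaves no tangency. If $\Delta$ is double, the closure of $E$ thickens to a level annulus, and $Z$ descends from both of its edges. Bend this annulus into a fold. Finally, apply the inverse isotopy to $f$ instead of moving $Z$.
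\end{proof}

The next proposition is a local form of the lemmas of Haken and Casson--Gordon \cite{CG}; compare \cite{Sc}. What matters here is that $f$ changes only near $Z$.

\begin{proposition}\label{prop:surgery}
In each of the following situations we can change $f$ in a small neighborhood of $Z$, without changing $\Sigma(f)$, so as to obtain the stated conclusion.
\begin{enumerate}
\item[(a)] Let $Z$ be a union of disjoint discs bounded by regular level circles. Then every level, apart from those very close to a tangency or to $\partial Z$, is surgered along all its circles of intersection with $Z$. There is one new critical point of index one or two for each saddle and each boundary circle of $Z$. It lies on the corresponding surgered level surface, at nearly the same height. All other new critical points are extrema.
\item[(b)] Let $Z$ be a sphere. Then the levels are changed by surgeries along circles, and some regular level acquires a component parallel to $Z$.
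\end{enumerate}
\end{proposition}

\begin{proof}
For (a), remove simple caps until each disc has a single tangency. Then make one more birth on each disc, and move the new point of index one or two to the height of the boundary, as in Lemma~\ref{lem:cap}.

For (b), remove simple caps until $Z$ has two tangencies, and let $t$ be a height between them. Take disjoint parallel copies of the upper and lower hemispheres, each prolonged a little past $t$, and apply (a). The level $t$ then has a component made of the two hemispheres and an annulus.
\end{proof}

\begin{proposition}\label{prop:ball}
If two height functions agree outside a union of disjoint balls in $M-L$, then the bridge surface of larger genus is a stabilization of the other.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:surgery}(b) to the boundaries of slightly larger balls, in the same way for both functions. Then replace the functions inside the resulting level spheres by functions with one critical point. The two functions are now equal, and both original surfaces are stabilizations of the new one.
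\end{proof}

\subsection{Tidying}

From now until Section~\ref{s:proof} we assume that $M-L$ is irreducible and that $(M,L)\ne(S^3,\emptyset)$. So every sphere in $M-L$ bounds exactly one ball there.

Let $K\supset L$ be a compact subcomplex. Consider two operations.
\begin{enumerate}
\item Suppose that a sphere in a regular level misses $K$, and that its ball meets $K$ or contains more than one critical point. Delete the part of $K$ in the ball, and replace $f$ there by a function with one critical point.
\item Suppose that the level spheres around an extremum grow, without meeting $K$, until a critical point $q$ joins them to another component of the level. Move the value of the extremum close to $f(q)$, and cancel the two points.
\end{enumerate}
The second operation is supported away from $K$. Up to isotopy, both operations affect the levels only by deleting components or replacing them by spheres. They can be applied only finitely often. When neither applies we call $f$ \emph{tidy}. The original bridge surface is a stabilization of the tidy one.

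\begin{proposition}\label{prop:tidy}
The number of critical points of a tidy function is bounded in terms of $g(f)$ and the number of local extrema of $f|K$. (A connected set of local extrema counts once.)
\end{proposition}

\begin{proof}
Follow the spheres around a minimum outside $K$ until they first meet $K$ or a critical point $q$. If they meet $K$, they do so at a local minimum of $f|K$, which is different for different minima of $f$.

Suppose that they meet $q$. If $q$ has index three, then $(M,L)=(S^3,\emptyset)$. The same holds if $q$ has index two, since each of the two resulting spheres bounds a ball with one critical point. So $q$ has index one, and by tidiness both its feet are on the sphere. It therefore gives a loop in $\Gamma(f)$. These loops are disjoint, so there are at most $g(f)$ of them.

This bounds the number $c_0$ of minima. The number of index one points is $g(f)+c_0-1$. Now apply the same argument to $-f$.
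\end{proof}

\section{Introducing scaffolds}\label{s:scaffolds}

Let $f,f'$ be height functions of genus at most $g$, each with at most $n$ maxima on $L$.

\subsection{Leaves and rooms}

An annulus is \emph{vertical} if it has no tangencies with the levels of $f$ and its boundary circles are level. A \emph{scaffold} $K$ is the union of $L$ and finitely many disjoint \emph{pieces} in $M-L$, subject to conditions (S1)--(S3) below. The pieces miss the critical points of both functions, and are of three kinds.
\begin{enumerate}
\item A \emph{wall} is a vertical annulus on which $f'$ is constant.
\item A \emph{finned block} is a block $W$ together with some vertical annuli, its \emph{fins}, each having one edge in the interior of $W$. Fins on the same side of $W$ are disjoint. Near the whole piece, $f$ and $f'$ have the same level surfaces.
\item A \emph{finned graph} starts from a component $G$ of the intersection of a level of $f$ with a level of $f'$, along which the two levels are transverse except for two saddle tangencies. Its fins are some of the short vertical annuli in the level of $f'$ which run up or down from $G$.
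\end{enumerate}
The \emph{size} of $K$ is the number of pieces and fins, plus the sum of $|\chi(W)|$ over the blocks. The \emph{free edges} are the edges of the walls and the unattached edges of the fins.

Put $N=M-K$. An \emph{event} is a critical point of $f$, a free edge, a block or a graph $G$. A \emph{leaf} is a component of $f^{-1}(t)\cap N$. It is \emph{singular} if its closure meets an event. A \emph{room} is a component of the union of the nonsingular leaves. Each room is a product $H\times(a,b)$ on which $f$ is the projection, and we write $H_t=H\times\{t\}$. Near $L$, and near the walls and fins away from their feet, both functions are invariant under a circle action. So each end of a nonsingular leaf is foliated by circles on which $f'$ is constant.

The \emph{complexity} of a leaf $H$, and of its room, is
\[ c(H)=4\,\text{genus}(H)+\#\{\text{ends of }H\}. \]
We call $H$ \emph{small} if $c(H)\le3$. This means that $H$ is a sphere, disc, annulus or pair of pants. If we cut $H$ along an essential curve, or surger it along a nontrivial curve, every component has smaller complexity.

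We require the following.
\begin{enumerate}
\item[(S1)] Different events have different heights.
\item[(S2)] Each singular leaf adjacent to a block is a disc, or an annulus with only one end on the block.
\item[(S3)] The singular leaves adjacent to a graph are small, and so are the leaves of the rooms which end at it.
\end{enumerate}

Surgery along generic discs or spheres in $N$ preserves these conditions and does not raise the complexity of any leaf. The same is true of tidying, which can also merge or delete rooms but does not divide a room whose leaves are not spheres. If $f$ is tidy and $K$ has bounded size, then Proposition~\ref{prop:tidy} bounds the number of events, and hence the number of rooms.

\subsection{The ends of a top room}

Let $c$ be the largest complexity of a room, and suppose that $c\ge4$. A room of complexity $c$ is a \emph{top room}. Let $H\times(a,b)$ be one. We describe its lower end; the upper end is similar.

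By (S3), the event at height $a$ is a block, a free edge, or a critical point of index one or two. If it is the upper edge of a wall or fin, then the leaves just above it contain a circle parallel to that edge. If it is an index one point, they contain its belt circle. In these two cases we call the circle the \emph{marker}. In the other cases there is no marker.

\begin{lemma}\label{lem:overlap}
Suppose that the event at height $a$ is not a block. Let $\gamma\subset H$ be a nontrivial curve which misses the marker. Then the vertical annulus over $\gamma$ can be prolonged in $N$ a little below $a$. Let $H^-$ be a leaf which it meets there. If $c(H^-)=c$, then $\gamma$ is nontrivial in $H^-$. If $\gamma$ is essential in $H$, then all components of $H^--\gamma$ have complexity less than $c$.
\end{lemma}

\begin{proof}
The first claim is clear. If there is a marker, then $H^-$ is a component of the result of cutting or surgering $H$ along it. In the case of cutting, the marker is nontrivial, since $c$ is maximal. If there is no marker, then $H^-$ is obtained by gluing $H$ to a leaf along an end, or by tubing it to a leaf. Since $c$ is maximal, that leaf is a disc or annulus in the first case and a sphere in the second. In every case the remaining claims follow, because these operations do not raise the complexity of the components of $H-\gamma$.
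\end{proof}

So we may let a new wall or fin overlap the end of a top room. A neighboring top room is shortened but not divided, and no top room is created.

\section{Removing the large rooms}\label{s:rooms}

\begin{proposition}\label{prop:step}
Let $K$ be a scaffold of bounded size whose top rooms have complexity $c\ge4$. Then we can change $f$, $f'$ and $K$, without changing $\Sigma(f)$ or $\Sigma(f')$, so that the size is still bounded, no room has complexity greater than $c$, and fewer rooms have complexity $c$.
\end{proposition}

The proof occupies Sections~\ref{ss:block}--\ref{ss:split}. Fix a top room $R=H\times(a,b)$.

\subsection{A room which ends at a block}\label{ss:block}

Suppose that one end of $R$ is a block $W$. Choose an essential curve $\gamma\subset H$ which misses the marker at the other end. By (S2) we may take $\gamma$ to lie over $W$. Attach a fin to $W$ along $\gamma$, running through $R$ and a little past its other end. If both ends are blocks, use instead two parallel fins, one from each block, whose heights overlap.

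A very short fin lies in the region where $f$ and $f'$ have the same levels. An isotopy fixed near $K$ stretches it vertically to the fin we want. Apply this isotopy to $f'$, but not to $f$. We have a scaffold again, every leaf of $R$ has been cut along $\gamma$, and Lemma~\ref{lem:overlap} finishes the proof in this case.

\subsection{Comparing the two functions}\label{ss:compare}

Now suppose that neither end of $R$ is a block. Choose $a'<b'$ close to $a$ and $b$. Let $H^0\subset H$ be a compact core which contains the markers, and whose boundary stays in the circle-invariant region for heights in $[a',b']$. Write $f'_t$ for the restriction of $f'$ to $H^0\times\{t\}$.

After an isotopy of $f'$ supported in $N$, the circles of $\partial H^0$ are regular level circles of every $f'_t$, and the markers are regular level circles of $f'_{a'}$ and $f'_{b'}$. In an invariant solid torus this is a two-dimensional matter: we shrink an arc in a cross-section and turn it. Near a critical point, where $f=\pm(x^2+y^2-z^2)+\text{const}$, we arrange that $f'=z+\text{const}$.

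Then perturb $f'$ so that the family $f'_t$ is generic in the sense of Cerf \cite{Ce,RS1}. Each level of each $f'_t$ contains at most two critical points. If it contains two, they are nondegenerate, they are regular points of $f'$, and $a'<t<b'$.

Call a subset of $H^0$ \emph{negligible} if it lies in a disjoint union of discs and collars of boundary circles. Define
\[ \ell(t)=\sup\{s:\{f'_t\le s\}\text{ is negligible}\},\qquad u(t)=\inf\{s:\{f'_t\ge s\}\text{ is negligible}\}. \]
These functions are continuous, and $\ell(t)\le u(t)$ because $H$ is not small. A family of disjoint trivial and peripheral circles has one \emph{main} complementary component, whose complement is negligible. Hence a regular level $s$ of $f'_t$ contains an essential circle exactly when $\ell(t)<s<u(t)$.

There are three cases, with extrema taken over $[a',b']$:
\[ \min u<\max\ell\ \ (\text{spanning}),\qquad \min u=\max\ell,\qquad \min u>\max\ell\ \ (\text{splitting}). \]
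We say that $s$ \emph{splits} $R$ if $\ell(t)<s<u(t)$ for all $t\in[a',b']$. This is an open condition on $s$.

\subsection{The spanning case}\label{ss:span}

Choose generic $t_1\neq t_2$ and $s$ with $u(t_1)<s<\ell(t_2)$. Let $P$ be the part of $H^0\times[a',b']$ between the heights $t_1$ and $t_2$. The level $\{f'=s\}$ meets the two ends of $P$ in trivial and peripheral circles, and meets the sides of $P$ in level circles. The main component of one end lies below this level, and that of the other lies above it.

Surger the level along the trivial circles in the ends, innermost first. Then compress it inside $P$ as far as possible. By Proposition~\ref{prop:surgery}(a), applied to $f'$ and to each disc prolonged a little past the level, we may assume that the result is still a level of $f'$.

Push the remaining boundary circles into the sides of $P$. By \cite[Proposition 3.1]{W2}, each component of the level in $P$ is now a sphere, an annulus parallel into a side of $P$, or a surface isotopic to $H^0\times\{t\}$. An arc joining the two main components crosses the level an odd number of times, so there is a component of the last kind. After an isotopy of $f'$ in $N$, the surface $W=H^0\times\{t\}$ is a block.

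Add $W$ to $K$. Condition (S2) holds. The room $R$ is divided into two top rooms which end at $W$, and Section~\ref{ss:block} removes them both.

\subsection{The borderline case}\label{ss:border}

Let $s_0=\min u=\max\ell$. If $u(t_1)=\ell(t_2)=s_0$ with $t_1\ne t_2$, subtract from $f'$ a small bump function which is constant on $H^0\times\{t_1\}$. This puts us in the spanning case. So we may assume that $\ell(t_0)=u(t_0)=s_0$, and that
\begin{equation}\label{eq:border}
\ell(t)<s_0<u(t)\qquad\text{for all }t\ne t_0 .
\end{equation}

The levels $s_0\pm\epsilon$ of $f'_{t_0}$ consist of trivial and peripheral circles. Their main complementary component $Q$ lies between the two levels, so it is a neighborhood of a component $G$ of $\{f'_{t_0}=s_0\}$. Since $Q$ is $H$ with extra holes, it is not small. Therefore $G$ contains two saddles. The components of $H_{t_0}-G$ are discs and annuli.

For $t\ne t_0$ near $t_0$, the graph $G$ resolves into circles of $\{f'_t=s_0\}$. By \eqref{eq:border} one of them is essential. So the values of the two saddles lie on opposite sides of $s_0$, since otherwise these circles would be parallel to $\partial Q$. The circles therefore cut $Q$ into parts with at most one saddle each, and so they cut $H$ into small surfaces. This remains true if we cut only along the essential ones, because the others bound discs or collars.

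Add $G$ to $K$, with a short fin along each essential circle of each of the two resolutions. Condition (S3) holds. The room $R$ is replaced by rooms of lower complexity and two top rooms $R_1,R_2$. At the new ends of $R_1$ and $R_2$ the markers are regular level circles of $f'_t$. By \eqref{eq:border}, every $s$ close enough to $s_0$ splits both $R_1$ and $R_2$. We remove them together in the next subsection.

\subsection{The splitting case}\label{ss:split}

Choose a generic $s$ which splits $R$, and put $S=\{f'=s\}\cap N$. By Lemma~\ref{lem:standard}(c), $S$ has bounded total genus. Its ends lie on $L$ and on the fins of blocks, so their number is bounded. Hence any family of disjoint nontrivial circles in $S$ falls into boundedly many parallel classes.

There are three steps. In the borderline case we carry out the first two in each of $R_1$ and $R_2$, with the same $S$, and the third only once.

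\smallskip
\noindent\textbf{Step 1: a chain of curves.}
Finitely many singular heights for $S$ divide $[a',b']$ into intervals $I_0<\dots<I_m$. For $t\in I_i$ the set $S\cap H_t$ is a family of circles, at least one of which is essential in $H$. Circles from the same or adjacent intervals are disjoint up to isotopy in $H$.

Call a circle of $S\cap H_t$ \emph{low} if it is nontrivial in $H$ and bounds a disc in $S$ which leaves it downward and whose interior meets $H_t$ only in circles trivial in $H$. Define \emph{high} in the same way, with the disc leaving upward. Let $I_j$ be the last interval with a low circle, and put $j=-1$ if there is none. Let $I_k$ be the first interval with $k\ge j$ that has a high circle, and put $k=m+1$ if there is none. By an innermost disc argument,
\begin{equation}\label{eq:trivial}
\text{for }j<i<k,\text{ a circle over }I_i\text{ which is trivial in }S\text{ is trivial in }H.
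\end{equation}

We claim that the circles over these middle intervals lie in boundedly many isotopy classes in $H$. Choose one height in each middle interval, and let $\alpha$ and $\beta$ be the first and last. Consider the circles at the chosen heights which are nontrivial in $S$. They form boundedly many parallel families in $S$.

Take the annulus between two consecutive members of a family. Remove from it the discs bounded by circles at the chosen heights. What is left lies either inside $H\times[\alpha,\beta]$ or outside $H\times(\alpha,\beta)$. In the first case the two members are homotopic in $H$, by \eqref{eq:trivial}, and hence isotopic. In the second case both lie in $H_\alpha\cup H_\beta$. So every nontrivial isotopy class which occurs is represented by the first member of a family, or by a circle in $H_\alpha$ or $H_\beta$. The circles in one leaf are disjoint, and $c(H)$ is bounded, so the claim follows.

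Now choose an essential circle over the first middle interval. Pass to a circle of the same class over the last middle interval in which that class occurs. Then pass to an essential circle over the next interval, and repeat. No class is chosen again after we leave it. Put a low circle over $I_j$ at the beginning, if there is one, and a high circle over $I_k$ at the end, if there is one.

We obtain boundedly many circles $\gamma_0,\dots,\gamma_r\subset S$, at increasing heights, such that consecutive ones are disjoint up to isotopy in $H$. Unless $\gamma_0$ was chosen as the low circle, we take it at height $a'$. There it misses the marker, which lies in a different level of $f'$. The same applies to $\gamma_r$ and $b'$. All the circles other than the low and high ones are essential in $H$ and nontrivial in $S$.

\smallskip
\noindent\textbf{Step 2: walls.}
Choose the product structure on $R$ so that consecutive $\gamma_i$ have disjoint projections to $H$. Take disjoint vertical annuli $A_i\supset\gamma_i$ such that the heights of consecutive ones overlap. If $\gamma_0$ is the low circle, let $A_0$ begin just below it. Otherwise prolong $A_0$ past $a$, using Lemma~\ref{lem:overlap}. Treat $A_r$ in the same way.

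An isotopy supported near the $A_i$ stretches a thin neighborhood of $\gamma_i$ in $S$ onto $A_i$. Apply it to $f'$, so that $A_i\subset S$. Add the $A_i$ to $K$ as walls, except for those through the low and high circles. The new scaffold has bounded size. Its top rooms are the other old top rooms, possibly shortened, and the parts of $R$ which no wall crosses. Call these parts the \emph{remnants}.

If there is a low circle, its disc together with $A_0$ forms a disc $Z^-\subset S$. This disc misses the new walls, whose cores are nontrivial in $S$. It has the following property.
\begin{enumerate}
\item[$(*)$] Starting from its boundary, $Z^-$ descends along a vertical annulus over $\gamma_0$ to a height $\tau$, and all its other circles in $H_\tau$ are trivial in $H$.
\end{enumerate}
By $(*)$, $Z^-$ has a nontrivial circle in every leaf $H_t$ with $t<\tau$ to which it is transverse. Otherwise we could cap off its trivial circles at heights $t$ and $\tau$ and contract $\gamma_0$ in $H\times[t,\tau]$.

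A high circle gives a disc $Z^+$ with the symmetric property. If some of these discs are nested in $S$, replace them by disjoint parallel copies. Let $Z$ be their union, in general position. Then every generic leaf of every remnant meets $Z$ in a nontrivial circle.

\smallskip
\noindent\textbf{Step 3: surgery.}
Surgery along $Z$ will destroy the remnants, but we must make sure that it does not divide another top room. Among all systems of disjoint discs in the complement of the new scaffold which have the same vertical annuli and satisfy $(*)$ or its mirror image, choose $Z$ to have the fewest saddles.

Let $R^*=H^*\times(a^*,b^*)$ be a top room which is not a remnant. Let $J$ be the set of generic heights at which all circles of $Z$ in $H^*$ are trivial. Take $t_1<t_2$ in $J$. The vertical annuli in $(*)$ miss $H^*\times[t_1,t_2]$: they can enter $R^*$ only by overlapping one of its ends, and there they are nontrivial by Lemma~\ref{lem:overlap}.

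In each disc keep only the component of the complement of $H^*\times(t_1,t_2)$ which contains the boundary. Close up the new boundary circles by disjoint discs, each with one center, lying just inside $H^*\times[t_1,t_2]$. This is possible because those circles are trivial in $H^*$. The new system still satisfies $(*)$. By minimality, $Z$ had no saddle in $H^*\times[t_1,t_2]$. It follows that $Z$ had no nontrivial circle there either. So, up to finitely many points, $J$ is an interval over which $Z$ has no saddles in $R^*$.

Now apply Proposition~\ref{prop:surgery}(a) to $f$ and $Z$. In the remnants, and in $R^*$ at heights outside $J$, the leaves are surgered along nontrivial circles, so their complexity drops. Over $J$ each leaf becomes a copy of $H^*$ together with some spheres. These copies meet no new critical point, except at the ends of $J$, so they form a single room. Thus the remnants yield no top room, and each $R^*$ yields at most one. This proves Proposition~\ref{prop:step}.\qed

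\subsection{Terminal scaffolds}

Call a scaffold \emph{terminal} if $f$ is tidy, every room has small leaves, and $N$ is irreducible.

\begin{proposition}\label{prop:terminal}
Let $\Sigma,\Sigma'$ be as in Theorem~\ref{thm:main}. There are height functions $f,f'$ with a terminal scaffold, of size bounded in terms of $g$ and $n$ alone, such that $\Sigma$ is a stabilization of $\Sigma(f)$ and $\Sigma'$ is isotopic to $\Sigma(f')$.
\end{proposition}

\begin{proof}
Start with $K=L$ and a tidy $f$. All rooms have complexity at most $4g+2n$, and their number is bounded. Boundedly many applications of Proposition~\ref{prop:step} remove all the top rooms. After tidying, the size and the number of rooms are again bounded, and the largest complexity has dropped. After at most $4g+2n$ such rounds all leaves are small.

Suppose that a sphere in $N$ bounds no ball in $N$. Then its ball in $M-L$ contains a piece of $K$. Make the sphere level by Proposition~\ref{prop:surgery}(b), and tidy. The leaves stay small and the number of pieces drops. Repeating this makes $N$ irreducible.
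\end{proof}

\section{Finiteness}\label{s:finite}

Let $U\subset M$ be a compact submanifold which contains $L$ and the blocks in its interior. Two functions on $U$ are \emph{equivalent} if they differ by an increasing reparametrization of $\R$ and an isotopy of $M$ which preserves $U$ and $L$, fixes the blocks, and moves their collars only vertically. Applying such a change to a height function does not alter its bridge surface, either in $M$ or in any regluing of $M$. So we may normalize $f$ and $f'$ independently.

We use the following observation repeatedly. Near a surface $F$, a function without critical points is determined up to isotopy by its restriction to $F$ and the sign of its normal derivative along the tangencies. Indeed, the linear path between two such functions has no critical points near $F$.

\subsection{The first function}

\begin{proposition}\label{prop:first}
The terminal scaffolds of bounded size fall into finitely many families with the following property. Each family has a member $(M_0,L_0,K_0,f_0,f'_0)$, with a regular neighborhood $U$ of $K_0$ and some extra annular blocks in $U$. Up to equivalence, every member of the family is obtained by regluing the blocks of $(M_0,L_0,f_0,f')$, for some height function $f'$ which agrees with $f'_0$ on $U$.
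\end{proposition}

\begin{proof}
Choose one leaf in each room. In each end of that leaf choose a thin annulus in the circle-invariant region. Turn the levels of $f'$ near this annulus by an invariant isotopy, so that it becomes a block. These are the extra blocks. Let $U$ be a thin regular neighborhood of $K$ which contains them.

On each side of an old block $W$, the feet of the fins form a family of boundedly many disjoint circles. There are finitely many such families up to the action of $\Mod(W)$. By regluing $W$ we make both families standard at once.

There are now finitely many possibilities for $K$, and finitely many for each of $f|U$ and $f'|U$ up to equivalence. Near $L$ a function is determined by the order of its extreme values. Near a piece it is determined by the model in Section~\ref{s:scaffolds} and by coorientations. The relative order of all the values involved is a further finite choice.

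There are boundedly many singular leaves. They have bounded topology and are attached to $U$ along level circles. So there are finitely many possibilities for the union $V$ of $U$ with a thin neighborhood of the singular leaves, together with the function $f|V$.

The rest of $M$ consists of one product $H\times I$ for each room, attached to $V$ along its whole boundary by a level-preserving map. Two ways of attaching it differ by an element of $\Mod(H)$. Since $H$ is small, $\Mod(H)$ is generated by twists about the boundary circles. Regluing the extra blocks realizes all these twists. It does not change $U$ or the two functions on it, since they are circle-invariant there. After this regluing, $(M,L,K,f)$ belongs to a finite list.
\end{proof}

Fix one family, and let $X$ be the closure of $M_0-U$. The first function is now fixed, but $f'$ is still unknown on $X$.

\subsection{Cutting into handlebodies}

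\begin{lemma}\label{lem:cut}
There is a properly embedded incompressible surface $\cF\subset X$, made of discs, annuli and pairs of pants, whose boundary circles are level for $f'_0$, and which cuts $X$ into handlebodies.
\end{lemma}

\begin{proof}
Start with one leaf of $f_0$ from each room, together with the singular leaves adjacent to blocks and graphs. These surfaces are small. Their ends are foliated by circles on which $f'_0$ is constant, so we can take their boundaries in $\partial U$ to be level for $f'_0$.

Each complementary region $Y$ is a ball, or a product $H\times I$ with $H$ small, possibly with a 2--handle attached along a simple closed curve in $H\times\partial I$. A simple closed curve in $\cF\cap\partial Y$ is trivial or peripheral in $H$. The quotient of $\pi_1(H)$ by any set of peripheral classes is free. Therefore:
\begin{enumerate}
\item[$(**)$] For every region $Y$, the quotient of $\pi_1(Y)$ by any set of simple closed curves in $\cF\cap\partial Y$ is free.
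\end{enumerate}

Compress $\cF$ as far as possible. Each compression attaches a 2--handle to one region along such a curve, and cuts one region along a disc. The first operation clearly preserves $(**)$. So does the second, because free factors of free groups are free. The components of $\cF$ stay small, and $\partial\cF$ is unchanged.

Finally discard the spheres, which bound balls because $X$ is irreducible. Each region is now irreducible and has free fundamental group, so it is a handlebody.
\end{proof}

\subsection{Untwisting annuli}

Lemma~\ref{lem:cap} controls a function on a disc. On an annulus it may leave any number of folds, and this is where twists along tori are needed. In this subsection, levels and heights refer to $f'$.

\begin{proposition}\label{prop:annuli}
Let $Y$ be a compact oriented 3--manifold. Suppose that $f'$ and $f'|\partial Y$ are Morse functions with boundedly many critical points. Let $\cA\subset Y$ be a union of boundedly many disjoint properly embedded annuli, with level boundary, whose cores are nontrivial in $\pi_1(Y)$ and whose only tangencies are folds. Then there is a product $\theta$ of twists along tori and isotopies, supported in the interior of $Y$, such that the only tangencies of $\theta(\cA)$ are boundedly many folds.
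\end{proposition}

\begin{proof}
We shall enclose $\cA$ in a circle bundle $E$ of bounded complexity, on whose fibers $f'$ is constant.

Call a height \emph{special} if it is a critical value of $f'$ or $f'|\partial Y$, or the height of a circle of $\partial\cA$. We may assume that no fold has special height. Cut $Y$ just above and just below each special height. This divides $Y$ into boundedly many \emph{thin} slabs, in which $\cA$ is vertical, and \emph{thick} slabs, which are products. All the levels have bounded topology.

In a special level, group together circles of $\cA$ which are parallel through annuli that miss the singular points. There are boundedly many groups. Enclose each group in an annulus, which we call a \emph{band}, and put the product of the band with the height interval of the thin slab into $E$. At each circle of $\partial\cA$ use a small solid torus around the end of $\cA$ instead.

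In a thick slab $F\times I$, the components of $\cA$ are incompressible annuli with boundary in $F\times\partial I$. We apply \cite[Section 3]{W2}. After an isotopy fixing the boundary of the slab, and for a suitable level-preserving product structure, each component is either vertical or parallel into an end of the slab and contained in a thin collar of that end.

In each end, and for each isotopy class of circles of $\cA$ there, choose one band. It should contain the bands of that class from the adjacent thin slab, and the annuli into which the components of that class are parallel. On a torus component of $F$, use the whole torus as the band. Put the product of this band with the collar into $E$. For each class of vertical components, join the two collars by a narrower band (or the whole torus) times the rest of $I$, chosen to contain all those components.

Now $E$ is a union of boundedly many products of a band with an interval, stacked along sub-bands. Fiber each band by circles, compatibly on the overlaps. After a further isotopy in the collars, $\cA$ is a union of fibers. The base $B$ is a surface made of boundedly many rectangles and annuli, on each of which $f'$ is the vertical coordinate. The image of $\cA$ is a system $\alpha$ of boundedly many disjoint arcs with endpoints on $\partial B$.

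There are finitely many possibilities for $B$, with its function and these endpoints. For each one, the arc systems with the given endpoints fall into finitely many orbits under the diffeomorphisms which fix $\partial B$. Dehn twists about two-sided curves generate a subgroup of finite index in $\Mod(B)$; see \cite{St} for nonorientable $B$. Choose a representative of each orbit of this subgroup. Then a product of Dehn twists and an isotopy carry $\alpha$ to a system on which $f'$ has boundedly many critical points.

Since $Y$ is orientable, the preimage of a two-sided curve in $B$ is a torus, and the Dehn twist lifts to a twist along that torus. Let $\theta$ be the product of the lifts and the isotopies used above.
\end{proof}

\subsection{The second function}

Let $f'$ be a height function on $M_0$ of genus at most $g$ which agrees with $f'_0$ on $U$. We allow four kinds of change in $f'$: equivalence, cap removal in $X$, tidying in $X$, and composition with twists along tori in $X$. The last three are supported away from the blocks, so they make sense in every regluing of $M_0$.

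\begin{proposition}\label{prop:second}
There is a finite set of height functions on $M_0$, having the blocks as levels, with the following property. Every such $f'$ can be changed, in the allowed ways, into a function which agrees with a member of the set outside a union of disjoint balls missing $L_0$ and the blocks, and whose genus is at least that of the member.
\end{proposition}

\begin{proof}
We enlarge $U$ three times. Each time we show that the restriction of $f'$ to the larger set lies in one of finitely many equivalence classes, and we then fix a representative of each class. Let $\cF$ be as in Lemma~\ref{lem:cut}, and arrange that it is transverse to the levels of $f'$ along its boundary.

\smallskip
\noindent\textbf{Discs and pants.}
Remove all simple caps from $\cF$, and then turn the double caps into folds (Lemma~\ref{lem:cap}). A disc of $\cF$ now has one tangency. The other components have no centers, so all their level circles are nontrivial. By Euler characteristic an annulus has only folds, and a pair of pants has folds and one saddle. A neighborhood of the level curve through that saddle is a core of the pair of pants, and the core is unique up to isotopy.

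Add neighborhoods of the discs and of these cores to $U$, obtaining $U_1$. There are finitely many possibilities for $f'|U_1$. Let $Y$ be the closure of $M_0-U_1$. It is irreducible, because $X$ is irreducible and no core lies in a ball. What remains of $\cF$ is a union $\cA$ of annuli whose cores are nontrivial in $\pi_1(Y)$.

\smallskip
\noindent\textbf{Annuli.}
Tidy $f'$ relative to $U_1$. A level sphere in $Y$ misses $\cA$, since the level circles of $\cA$ are not null-homotopic. Its ball therefore misses both $U_1$ and $\cA$, and tidying changes nothing near them. By Proposition~\ref{prop:tidy}, $f'$ now has boundedly many critical points.

Apply Proposition~\ref{prop:annuli} and replace $f'$ by $f'\circ\theta$. Now $\cA$ has boundedly many folds. A foliation of an annulus by circles is unique up to isotopy relative to the boundary. So $f'$ near $\cA$ is determined by the order of the heights of the folds and by the signs of the normal derivatives. Add a neighborhood of $\cA$ to $U_1$, obtaining $U_2$. There are finitely many possibilities for $f'|U_2$.

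\smallskip
\noindent\textbf{Handlebodies.}
The complement of $U_2$ is a union of handlebodies. For each possibility for $f'|U_2$, fix a generic system $D$ of discs which cuts them into balls. The number of critical points of $f'|\partial D$ is then fixed.

Remove all simple caps from $D$. Then no level curve of a saddle contains a loop. So the circles around each center grow until they touch $\partial D$ at a critical point of $f'|\partial D$. This bounds the number of centers, and the Poincar\'e--Hopf formula bounds the number of saddles. Since the mapping class group of a disc is trivial, there are finitely many possibilities for $f'$ on the union $U_3$ of $U_2$ and a neighborhood of $D$.

\smallskip
The complement of $U_3$ is a union of balls. For each of the finitely many restrictions to $U_3$ which occur, choose an extension to $M_0$ of least genus.
\end{proof}

\section{The proofs of the theorems}\label{s:proof}

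\subsection{Proof of Theorem~\ref{thm:main}}

Suppose first that $M-L$ is irreducible and $(M,L)\ne(S^3,\emptyset)$. For each family in Proposition~\ref{prop:first} and each function $f'_1$ in the finite set of Proposition~\ref{prop:second}, form the template with functions $f_0,f'_1$ and all the blocks, including the extra ones. Also form its variants in which each function is given at most $g$ births of indices $(1,2)$, away from the blocks. This is a finite set of templates, and it depends only on $g$ and $n$.

Given $\Sigma$ and $\Sigma'$, choose a terminal scaffold by Proposition~\ref{prop:terminal}. By Proposition~\ref{prop:first}, $(M,L)$ is a regluing of some $(M_0,L_0)$. In this regluing $\Sigma$ is a stabilization of $\Sigma(f_0)$, and $\Sigma'=\Sigma(f')$ for a function $f'$ which agrees with $f'_0$ on $U$.

Make the changes of Proposition~\ref{prop:second}, and view them in the reglued manifold. By Proposition~\ref{prop:ball}, $\theta\Sigma'$ is a stabilization of some $\Sigma(f'_1)$, where $\theta$ is a product of twists along tori in $M-L$. So one of our templates carries $(M,L,\Sigma,\theta\Sigma')$.

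An inessential torus in $M-L$ lies in a ball in $M-L$, or bounds a solid torus which either misses $L$ or meets it in its core. A twist along such a torus is isotopic to the identity of $(M,L)$. So these twists may be omitted from $\theta$.

The pairs $(S^3,\emptyset)$ and $(S^2\times S^1,\emptyset)$ need only finitely many templates, by \cite{W1}.

In every remaining case there is a separating sphere in $M-L$ which writes $(M,L)$ as a connected sum of two pairs, neither of them $(S^3,\emptyset)$. By Proposition~\ref{prop:surgery}(b) and Lemma~\ref{lem:standard}(b), both $\Sigma$ and $\Sigma'$ are connected sums of bridge surfaces for the two summands. Each summand uses at least one handle or bridge. So after fewer than $g+n$ such decompositions all summands are of the kinds already treated.

Two templates have a connected sum. At a point away from the link and the blocks, give both functions of the first template a standard maximum by a $(2,3)$ birth. Give both functions of the second a standard minimum by a $(0,1)$ birth. Delete balls around these points and glue, adding constants to the functions. Up to diffeomorphism, a connected sum of bridge surfaces depends only on the diffeomorphism types of its summands. So it is enough to include in $\cT(g,n)$ the connected sums of at most $g+n$ of the templates already found.\qed

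\subsection{Proof of Theorem~\ref{thm:words} and Corollary~\ref{cor:rational}}

Consider a template. Choose gradient-like fields for $f$ and $f'$ which are vertical in the collars of the blocks. Remove from the blocks small discs around the points where they meet the four graphs $\Gamma(\pm f)$ and $\Gamma(\pm f')$. Every mapping class of a block has a representative which fixes these discs, so the new template carries everything that the old one did.

The flow for $f$ identifies the complement of $\Gamma(f)\cup\Gamma(-f)$ with $\Sigma(f)\times\R$, in such a way that $L$ is vertical. A flow line meets a block at most once, so each block projects to $\Sigma(f)$ by an embedding. Regluing changes the map from the bottom of this product to the top by the composite of the corresponding $\varphi_j^{\pm1}$, in the order of their heights. So the gluing map of $\Sigma(f)$ is a block word $w(\varphi)$. In the same way the gluing map of $\Sigma(f')$ is a block word $w'(\varphi)$ in the same variables.

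List these pairs for the templates given by Theorem~\ref{thm:main} whose surfaces have types $(g,n)$ and $(g',n')$. The `if' part of Theorem~\ref{thm:words} holds by the definition of a template. The `only if' part follows from Theorem~\ref{thm:main}, since $\theta$ does not change a double coset.

For the corollary, take $(g',n')=(h,0)$, or take $(g',n')=(0,n')$ for each $n'\le m$, and forget the second word. The last assertion holds because the groups $G_j$, $\cH_{g,0}$ and $\cH_{0,n}$ are finitely generated \cite{Su,Hi}.\qed

\section{Open problems}\label{s:open}

\noindent(1) Find an explicit list of templates for 6--plats, and for Heegaard splittings of genus three. The first would reduce the classification of 3--bridge links to the double coset problem. How fast must the size of $\cT(g,n)$ grow?

\smallskip
\noindent(2) For fixed $n$, can the conditions in Theorem~\ref{thm:words} be tested in time polynomial in the lengths of $x$ and $y$? This would solve the link problem for $2n$--plats in polynomial time.

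\smallskip
\noindent(3) Is there a similar theorem for open books with pages of bounded complexity? Theorem~\ref{thm:main} applies to the associated Heegaard splittings, but it gives no control of the bindings.

\smallskip
\noindent(4) Birman and Menasco also asked for a Kirby calculus without stabilization. Is there one for framed links of bounded bridge number?

\end{document}
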